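# The sharp exponent for approximate subgroups of classical groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a $K$-approximate group $A$ generating a finite classical group $\Gamma$ of dimension $n$ satisfies $|A|\le (n^nK)^{O(n^2)}$ or $|A|\ge|\Gamma|/(2K)$. The exponent $n^2$ of $K$ is optimal up to an absolute constant. It follows that, for large sets, the best exponent in the product theorem for finite simple groups of Lie type of rank $r$ has order exactly $r^{-2}$. For sets of arbitrary size we obtain the exponent $c/(r^3\log 2r)$.

## 1. Introduction

Let $K\ge2$. A finite subset $A$ of a group is a *$K$-approximate group* if $1\in A=A^{-1}$ and $A^2\subseteq SA$ for some symmetric set $S$ with $|S|\le K$. Then $A^{m+1}$ is covered by $K^m$ left translates of $A$. Throughout, $c,C$ and all implied constants are positive and absolute, logarithms are to base 2, and rank means untwisted rank.

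### Previous results

Extending work of Helfgott [H1, H2], Breuillard, Green and Tao [BGT1, BGT2] proved that a $K$-approximate group $A$ generating $\Gamma=\mathrm{SL}_n(q)$ satisfies
$$|A|\le K^{C_n}\qquad\text{or}\qquad |A|\ge K^{-C_n}|\Gamma|, \tag{1}$$
and likewise for Chevalley groups. A closely related statement is the *product theorem* of [BGT2] and Pyber and Szabó [PS]. It says that if $A$ generates a finite simple group $G$ of Lie type of rank $r$, then $A^3=G$ or $|A^3|\ge|A|^{1+\varepsilon(r)}$, where $\varepsilon(r)>0$.

The dependence on the rank is not explicit in [BGT2] and is of tower type in [PS]. Examples in [PS] show that $\varepsilon(r)=O(1/r)$.

The strongest quantitative results I know are due to Bajpai, Dona and Helfgott [BDH1, BDH2]. For the varieties $Z$ needed in the product theorem, they prove estimates $|A\cap Z|\le C_1|A^{C_2}|^{\dim Z/\dim G}$ with $C_1,C_2\le\exp(r^{O(1)})$. They deduce that
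$$\operatorname{diam}G\le(2r)^{O(r^4)}(\log|G|)^{O(r^2)}\le(\log|G|)^{O(r^4)} \tag{2}$$
for untwisted classical groups whose characteristic exceeds the size of the matrices used. For small $q$, the bound $q^{O(r\log^2r)}$ of [HMPQ] is better. See [EMST] for a recent account. To my knowledge, no lower bound for $\varepsilon(r)$ polynomial in $1/r$ was known.

### New results

By a *finite classical group of dimension $n$* we mean one of $\mathrm{SL}_n(q)$ $(n\ge2)$, $\mathrm{SU}_n(q)$ $(n\ge3)$, $\mathrm{Sp}_n(q)$ $(n\ge4)$, or $\Omega_n^\epsilon(q)$ ($n\ge7$, with $q$ odd if $n$ is odd).

**Theorem 1.** *Let $A$ be a $K$-approximate group generating a finite classical group $\Gamma$ of dimension $n$. Then*
$$|A|\le(n^nK)^{Cn^2}\qquad\text{or}\qquad|A|\ge\frac{|\Gamma|}{2K}.$$
*If instead $A$ generates a Zariski-dense subgroup of one of the corresponding algebraic groups, over any algebraically closed field, then the first bound holds.*

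**Theorem 2.** *Let $A$ generate a finite simple group $G$ of Lie type of rank $r$, and suppose that $A^3\ne G$. Then:*

*(a) $|A^3|\ge|A|^{1+c/r^2}$ if $|A|\ge(2r)^{Cr^3}$;*

*(b) $|A^3|\ge|A|^{1+c/(r^3\log 2r)}$ in all cases.*

A simple example shows that the exponents in Theorems 1 and 2(a) have the right order.

**Proposition 3.** *Let $n=r+1\ge4$, $q\ge2n^2$ and $K=q^3$. Then $\Gamma=\mathrm{SL}_n(q)$ is generated by a $K$-approximate group $A$ with*
$$\min(|A|,|\Gamma|/|A|)\ge K^{n^2/12}.$$
*Its image $\bar A$ in $G=\mathrm{PSL}_n(q)$ satisfies $\bar A^3\ne G$ and $|\bar A^3|\le|\bar A|^{1+10/r^2}$.*

Here $q$ can be arbitrarily large. So the orders $n^2$ and $r^{-2}$ cannot be improved by allowing a larger prefactor or size threshold depending on the rank. I do not know whether the threshold in Theorem 2(a) can be removed. With no prefactor, our results place the best $C_n$ in (1) between $cn^2$ and $Cn^3\log n$.

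We also improve (2), and remove its restrictions on type and characteristic.

**Corollary 4.** *Every connected Cayley graph of a finite simple group $G$ of Lie type of rank $r$ has diameter at most $(2r)^{O(r^3)}(\log|G|)^{O(r^2)}\le(\log|G|)^{O(r^3)}$.*

### Method and credit

We select subsets of $A$ that are large relative to their Hilbert functions. Their stabilisers form a chain of algebraic groups, and conjugation by words of length about $2^j$ maps the $(j+1)$st group into the $j$th (§3). Either $A$ has few points on every hypersurface of moderate degree, or this chain shrinks fast enough to bound $|A|$ (§4). In the first case a pivot argument finishes the proof (§5).

The comparison of images and fibres in §3 is modelled on Larsen and Pink [LP]. Working with highly concentrated subsets is in the spirit of [PS]. Closures of bounded degree were studied through Hilbert functions by Nie and Wang [NW]. Pivoting on involved tori is the idea of [BGT1, BGT2, PS]. Our version needs only hypersurface estimates, and it uses Friedland's finiteness criterion for the multiplicative inverse eigenvalue problem [F]. The last step uses quasirandomness [G, NP, BNP].

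## 2. Preliminaries

Let $k$ be algebraically closed, $V=k^n$ and $N=n^2$. Let $\mathbf G\le\mathrm{SL}(V)$ be $\mathrm{SL}_n$ $(n\ge2)$, $\mathrm{Sp}_n$ $(n\ge4)$, or the identity component of $\mathrm O_n$ ($n\ge7$, with $\operatorname{char}k\ne2$ if $n$ is odd). We use these standard facts.

- $\mathbf G$ is connected, it is irreducible on $V$, and its proper closed normal subgroups are finite.
- $\dim\mathbf G\ge n(n-1)/2$, and $\mathbf G$ contains a matrix with $n$ distinct eigenvalues.
- $\mathbf G$ is an irreducible component of a subset of $\operatorname{End}V$ defined by equations of degree at most $n$.

An *algebra* will always be a unital subalgebra of $\operatorname{End}V$.

**Lemma 5.** *The only algebras normalised by $\mathbf G$ are $k$ and $\operatorname{End}V$.*

*Proof.* Let $R$ be such an algebra. The proper subspace $\operatorname{rad}(R)V$ is $\mathbf G$-invariant, so $R$ is semisimple. Being connected, $\mathbf G$ fixes each $R$-isotypic component of $V$. Hence $R$ is a full matrix algebra of some degree $s$ dividing $n$.

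If $1<s<n$, conjugation gives a homomorphism $\mathbf G\to\mathrm{PGL}_s$. It is nontrivial by Schur's lemma, so its kernel is finite. Then $\dim\mathbf G<s^2\le n^2/4$, a contradiction. ∎

### Closures of bounded degree

Let $\mathcal P_D$ be the space of polynomials of degree at most $D$ on $\operatorname{End}V$. It is invariant under left and right translation by $\mathrm{GL}(V)$.

A subset of $\mathbf G$ is *$D$-closed* if it is the common zero set in $\mathbf G$ of some elements of $\mathcal P_D$. Write $\operatorname{cl}_D(E)$ for the smallest $D$-closed set containing $E$. This operation commutes with translations by $\mathbf G$. For nonempty $E$ and $D'\ge D\ge1$ we have
$$\operatorname{cl}_{D'}(E)\subseteq\operatorname{cl}_D(E)\subseteq\operatorname{span}E.$$
Inversion on $\mathbf G$ has degree $n-1$. So if $Z$ is $D$-closed and $x$ is fixed, then $\{g\in\mathbf G:gxg^{-1}\in Z\}$ is $nD$-closed.

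For nonempty $E\subseteq\mathbf G$, put
$$\operatorname{St}_D(E)=\{g\in\mathbf G:gE\subseteq\operatorname{cl}_D(E)\}.$$
This set is $D$-closed. It consists of those $g$ for which $f\mapsto f(g\,\cdot)$ preserves the finite-dimensional space $\{f\in\mathcal P_D:f|_E=0\}$, so it is a group. Clearly
$$\operatorname{St}_D(E)\subseteq\operatorname{cl}_D(Ey^{-1})\qquad(y\in E). \tag{3}$$
If $E$ is a subgroup, it follows that $\operatorname{cl}_D(E)=\operatorname{St}_D(E)$. Thus the $D$-closure of a subgroup is a subgroup.

We use Bézout's inequality in the following form. Let $Z$ be an irreducible affine variety, and let $Z_i$ be the irreducible components of a subset of $Z$ cut out by equations of degree at most $D$. Then
$$\sum_i\deg(Z_i)D^{\dim Z_i}\le\deg(Z)D^{\dim Z}. \tag{4}$$
This follows by induction on $\dim Z$, intersecting with one equation that does not vanish identically on $Z$.

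### Hilbert functions and stable sets

For $E\subseteq\operatorname{End}V$, let $h_Q(E)=\dim(\mathcal P_Q|_E)$. This is increasing in $E$ and $Q$, and invariant under translations of $E$.

**Lemma 6.** *For $Q\ge1$ we have $h_{Q+D}(E)\le e^{ND/Q}h_Q(E)$.*

*Proof.* This is a weak form of Macaulay's theorem. Fix a graded monomial order. Let $\Delta\subseteq\mathbb N^N$ be the set of exponents of monomials that are not leading monomials of polynomials vanishing on $E$. Then $\Delta$ is downward closed, and $h_Q(E)=\#\{\alpha\in\Delta:|\alpha|\le Q\}$.

Consider triples $(\alpha,i,s)$ with $\alpha\in\Delta$, $|\alpha|=Q+1$ and $1\le s\le\alpha_i$. The map $(\alpha,i,s)\mapsto(\alpha-s\mathbf e_i,i)$ is injective on these triples. Hence $(Q+1)(h_{Q+1}-h_Q)\le Nh_Q$. Now iterate. ∎

A finite nonempty set $X\subseteq\mathbf G$ is *$(Q,\theta)$-stable* if
$$\frac{|X'|}{|X|}\le\Big(\frac{h_Q(X')}{h_Q(X)}\Big)^\theta\qquad\text{for all }X'\subseteq X.$$
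Left and right translates of stable sets are stable.

A *$(Q,\theta)$-core* of a finite nonempty set $E$ is a nonempty subset $Y$ maximising $|Y|/h_Q(Y)^\theta$. Thus
$$|Z|\le|Y|\Big(\frac{h_Q(Z)}{h_Q(Y)}\Big)^\theta\qquad\text{for all }Z\subseteq E. \tag{5}$$
In particular, $Y$ is stable and $|E|\le|Y|\,h_Q(E)^\theta$.

**Lemma 7.** *Let $X$ be $(Q,\theta)$-stable, where $\theta\ge2$, $D\ge1$ and $Q\ge4ND$. If $f\in\mathcal P_D$ does not vanish on all of $X$, then it has at most $(4ND/Q)^\theta|X|$ zeros in $X$.*

*Proof.* Let $X_0$ be the set of zeros and $X_1=X\setminus X_0$. Write $|X_0|=\alpha^\theta|X|$ and $|X_1|=\beta^\theta|X|$. Then $\alpha<1$ and $\alpha^2+\beta^2\ge1$.

The kernel of the restriction map $\mathcal P_Q|_X\to\mathcal P_Q|_{X_0}$ contains $f\mathcal P_{Q-D}|_X$. Put $\gamma=2ND/Q\le1/2$. By Lemma 6,
$$h_Q(X)\ge h_Q(X_0)+h_{Q-D}(X_1)\ge h_Q(X_0)+(1-\gamma)h_Q(X_1).$$
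Stability gives $1\ge\alpha+(1-\gamma)\beta$. Hence $(1-\alpha)^2\ge(1-\gamma)^2(1-\alpha^2)$. Dividing by $1-\alpha$ gives $1-\alpha\ge(1-\gamma)^2$, so $\alpha\le2\gamma$. ∎

## 3. A chain of subgroups

Sections 3 and 4 prove the following result.

**Theorem 8 (non-concentration).** *Let $D\ge1$ be an integer and $0<\eta\le1/(6K^3)$. Let $A\subseteq\mathbf G$ be a $K$-approximate group with $\operatorname{cl}_{nD}\langle A\rangle=\mathbf G$. Then at least one of the following holds.*

*(i) $|A|\le(n^{\log n}D/\eta)^{Cn^2}$.*

*(ii) Every $f\in\mathcal P_D$ that is not identically zero on $\mathbf G$ has at most $\eta|A|$ zeros in $A$.*

Fix such $A,D,\eta$. For $j\ge0$ put
$$\theta_j=2^{j+1},\qquad Q_j=N^j\lceil4n^4D/\eta\rceil.$$
We say *$j$-stable* and *$j$-core* for the parameters $(Q_j,\theta_j)$. Lemma 7 gives:

> $(*)$ A polynomial of degree at most $n^2D$ that vanishes on more than a proportion $\eta^{\theta_j}$ of a $j$-stable set vanishes on the whole set.

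Let $Y_j$ be a $j$-core of $A$, and let $H_j=\operatorname{St}_{nD}(Y_j)$.

**Lemma 9.** *(a) If $X\subseteq A^{3\theta_j}$ is $(j+1)$-stable, then $X^{-1}X\subseteq H_j$.*

*(b) If $t\in A^{\theta_j+2}$, then $tH_{j+1}t^{-1}\subseteq H_j$.*

*Proof.* (a) Write $Y=Y_j$, $\theta=\theta_j$, $Q=Q_j$ and $Q'=Q_{j+1}=NQ$. For $z\in XY$ and $0<u\le1$, put
$$F_z=X\cap zY^{-1},\qquad p(z)=|F_z|/|X|,\qquad Z_u=\{z\in XY:p(z)\ge u\}.$$
We claim that, if $Z_u$ is nonempty,
$$h_Q(Z_u)\cdot\min_{z\in Z_u}h_{Q'}(F_z)\le h_{Q'+Q}(X)\,h_Q(Y). \tag{6}$$

Let $s=h_Q(Z_u)$. Choose $z_1,\dots,z_s\in Z_u$ and $f_1,\dots,f_s\in\mathcal P_Q$ such that the matrix $(f_i(z_{i'}))$ is the identity. For each $i$, choose polynomials $g_{il}\in\mathcal P_{Q'}$ that restrict to a basis of $\mathcal P_{Q'}|_{F_{z_i}}$. The functions
$$(x,y)\mapsto f_i(xy)g_{il}(x)$$
on $X\times Y$ lie in $\mathcal P_{Q'+Q}|_X\otimes\mathcal P_Q|_Y$. They are linearly independent, as one sees by restricting a linear relation to each set $\{xy=z_i\}$. This proves (6).

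Since $X$ is $(Q',2\theta)$-stable, $h_{Q'}(F_z)\ge u^{1/(2\theta)}h_{Q'}(X)$ for $z\in Z_u$. By Lemma 6, $h_{Q'+Q}(X)\le e\,h_{Q'}(X)$. So (6) gives
$$h_Q(Z_u)\le e\,u^{-1/(2\theta)}h_Q(Y).$$
The set $Z_u\subseteq A^{3\theta+1}$ is covered by $K^{3\theta}$ translates of $A$. Applying (5) to each piece gives
$$|Z_u|\le(eK^3)^\theta u^{-1/2}|Y|.$$
With $\delta=\eta^{2\theta}$, we obtain
$$\sum_{z:\,p(z)\le\delta}p(z)\le\int_0^\delta|Z_u|\,du\le2(eK^3\eta)^\theta|Y|\le\frac{|Y|}2.$$

Each $z$ has exactly $p(z)|X|$ representations as $xy$ with $(x,y)\in X\times Y$. So $p(xy)>\delta$ for at least half of all such pairs. Hence there are $x_0\in X$ and $Y'\subseteq Y$, with $|Y'|\ge|Y|/2$, such that $p(x_0y)>\delta$ for all $y\in Y'$.

Let $f\in\mathcal P_{nD}$ vanish on $Y$. For $y\in Y'$, the function $x\mapsto f(x^{-1}x_0y)$ is given by a polynomial of degree at most $n^2D$, and it vanishes on $F_{x_0y}$. By $(*)$ it vanishes on $X$.

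Thus, for each $x\in X$, the polynomial $y\mapsto f(x^{-1}x_0y)$ vanishes on $Y'$. By $(*)$ again it vanishes on $Y$. So $x^{-1}x_0\in H_j$ for every $x\in X$, and (a) follows.

(b) Fix $y\in Y_{j+1}$ and apply (a) to
$$X=Y_{j+1}y^{-1}t^{-1}\subseteq A^{\theta_j+4}\subseteq A^{3\theta_j}.$$
Since $t^{-1}\in X$, we get $tY_{j+1}y^{-1}t^{-1}\subseteq H_j$. Now take $nD$-closures and use (3). ∎

## 4. Proof of Theorem 8

The hypothesis $\operatorname{cl}_{nD}\langle A\rangle=\mathbf G$ has three consequences:

- $\langle A\rangle$ is irreducible on $V$;
- it normalises no algebra other than $k$ and $\operatorname{End}V$;
- it normalises no infinite proper $D$-closed subgroup of $\mathbf G$.

Indeed, in each case the invariance condition is $nD$-closed, so it would pass to $\mathbf G$.

For an algebra $R$, let $\ell(R)$ be the composition length of $V$ as an $R$-module.

**Lemma 10.** *Let $R'\ne k$ and $R\ne\operatorname{End}V$ be algebras with $tR't^{-1}\subseteq R$ for all $t\in A^m$. Then $\ell(R')>m/3$.*

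*Proof.* For an algebra $T$, let $s(T)$ be the length of the socle of the $T$-module $V$. Let $\nu(T)$ be the number of isomorphism types of composition factors of $V$. Put
$$\pi=\ell+s+(\ell-\nu).$$
This is invariant under conjugation, and $0<\pi\le3\ell$.

None of the three summands decreases on passing to a subalgebra $T'\subseteq T$. This is clear for $\ell$ and $s$. For the third, let the distinct $T$-composition factors have multiplicities $m_i$ and $T'$-lengths $\ell_i$. Then
$$(\ell-\nu)(T')\ge\sum_i(m_i-1)\ell_i\ge(\ell-\nu)(T).$$

Suppose that $T'\subseteq T$ and $\pi(T')=\pi(T)$. Then $\ell$, $s$ and $\nu$ all agree. So the $T$-composition factors remain simple over $T'$, non-isomorphic ones remain non-isomorphic, and the two socles coincide. If the common socle is $V$, both algebras are semisimple. By Wedderburn's theorem they then have the same dimension, so $T'=T$.

For $0\le i\le m$, let $T_i\subseteq R$ be the algebra generated by all $tR't^{-1}$ with $t\in A^i$. For $i<m$ and $a\in A$ we have $aT_ia^{-1}\subseteq T_{i+1}$.

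Suppose that $\pi(T_i)=\pi(T_{i+1})$. Then every $a\in A$, including $a=1$, maps the $T_i$-socle onto the $T_{i+1}$-socle. So this socle is $A$-invariant, and it equals $V$. Consequently $aT_ia^{-1}=T_{i+1}$ for all $a\in A$. Thus $A$ normalises $T_i$, which is impossible.

Therefore $\pi(T_0)>\dots>\pi(T_m)>0$, and so $3\ell(R')\ge\pi(T_0)>m$. ∎

### Step 1: the dense case

Suppose that $\operatorname{cl}_D(Y_0)=\mathbf G$. Let $f\in\mathcal P_D$ be nonzero on $\mathbf G$, and let $Z$ be its zero set in $A$. For each $z\in\mathbf G$, the polynomial $y\mapsto f(zy)$ does not vanish on all of $Y_0$. By $(*)$ it has at most $\eta^2|Y_0|$ zeros there.

Count the pairs $(a,y)\in Z\times Y_0$ according to the value of $z=ay^{-1}\in A^2$. This gives $|Z||Y_0|\le K|A|\cdot\eta^2|Y_0|$, so (ii) holds.

From now on assume that $\operatorname{cl}_D(Y_0)\ne\mathbf G$. We shall prove (i).

### Step 2: making the chain normal

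By Lemma 9(b), $H_0\supseteq H_1\supseteq\cdots$. Let $M_j$ be the normal closure of the identity component $H_j^\circ$ in $M_0=H_0^\circ$. The $M_j$ form a descending chain of closed connected normal subgroups of $M_0$. Let $R_j$ be the algebra spanned by $M_j$. We claim that
$$tM_{j+1}t^{-1}\subseteq\operatorname{cl}_D(M_j),\quad\text{and hence}\quad tR_{j+1}t^{-1}\subseteq R_j,\qquad\text{for }t\in A^{\theta_j}. \tag{7}$$

Fix $x\in H_{j+1}^\circ$. The set of $g\in\mathbf G$ with $tgxg^{-1}t^{-1}\in\operatorname{cl}_D(M_j)$ is $nD$-closed. It contains $A^2$, because by Lemma 9(b) every element of $tA^2$ conjugates $H_{j+1}^\circ$ into $H_j^\circ$. By (3) we have $M_0\subseteq\operatorname{cl}_{nD}(A^2)$, so the set contains $M_0$. Since $\operatorname{cl}_D(M_j)$ is a group, (7) follows.

Let $W\subseteq V$ be an irreducible $M_0$-submodule. The image of $M_0$ in $\mathrm{GL}(W)$ is connected and irreducible, hence reductive. It is the product of a group of scalars and commuting simple factors $S_1,\dots,S_p$, where possibly $p=0$. Accordingly
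$$W=U_1\otimes\dots\otimes U_p,$$
where $U_l$ is an irreducible $S_l$-module of dimension $u_l\ge2$.

The images of the $M_j$ are nested connected normal subgroups. So we can order the factors so that the image of $M_j$ is the product of a group of scalars and $S_1\cdots S_{p_j}$, with $p=p_0\ge p_1\ge\cdots$. Every $M_j$-composition factor of $W$ then has dimension
$$w_j=u_1\cdots u_{p_j}.$$

We next show that $R_1\ne\operatorname{End}V$. Otherwise $W=V$ and $p_1=p_0$. As $\mathrm{SL}(V)$ contains only finitely many scalars, this forces $M_1=M_0$, and this group is infinite. By (7), $A$ then normalises $\operatorname{cl}_D(M_0)$, so $\operatorname{cl}_D(M_0)=\mathbf G$. But by (3), $\operatorname{cl}_D(M_0)$ lies in a translate of $\operatorname{cl}_D(Y_0)\ne\mathbf G$. This is a contradiction.

Lemma 10 and (7) now give, for $j\ge1$,
$$R_{j+1}=k\qquad\text{or}\qquad\ell(R_{j+1})>\theta_j/3. \tag{8}$$
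Choose $J$ with $3n\le2^J<6n$. Since $\theta_{J-1}=2^J$, (8) shows that $R_J=k$. As $M_J$ is connected, $M_J=1$.

### Step 3: a vector with small orbits

We claim that
$$\theta_jw_j\le12n\qquad\text{whenever }w_j>1. \tag{9}$$
This is trivial for $j\le2$. It therefore suffices to take $j\ge1$ with $w_{j+2}>1$ and show that $w_{j+2}\le3n/\theta_j$. In this situation $R_{j+1}\ne k$.

Let $t\in A^{\theta_j}$. By (7), $t^{-1}R_{j+1}t\subseteq R_0$, so $tW$ is an $R_{j+1}$-module. Also $tR_{j+2}t^{-1}\subseteq R_{j+1}$, so every $R_{j+1}$-composition factor of $tW$ has dimension at least $w_{j+2}$. The same is then true of the $R_{j+1}$-modules
$$V_i=\sum_{t\in A^i}tW\qquad(0\le i\le\theta_j).$$

If $V_{\theta_j}\ne V$, then the $V_i$ increase strictly, because $\langle A\rangle$ is irreducible. If $V_{\theta_j}=V$, then (8) applies. In both cases $V_{\theta_j}$ has more than $\theta_j/3$ composition factors. Hence $w_{j+2}\theta_j/3\le n$, which proves (9).

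Fix a nonzero pure tensor $v=v_1\otimes\dots\otimes v_p\in W$. Every vector in the orbit $M_jv$ has the form
$$\lambda\,v_1'\otimes\dots\otimes v_{p_j}'\otimes v_{p_j+1}\otimes\dots\otimes v_p\qquad(\lambda\in k,\ v_l'\in U_l). \tag{10}$$
This expression involves $d_j=1+u_1+\dots+u_{p_j}$ scalar parameters, and has degree at most one in each.

For fixed $l$, (9) gives $\theta_j\le12n/(u_1\cdots u_l)$ whenever $p_j\ge l$. The sum of these $\theta_j$ is therefore at most $24n/(u_1\cdots u_l)$. Also $\sum_{j<J}\theta_j<12n$. Hence
$$\sum_{j<J}\theta_jd_j\le12n+\sum_{l=1}^p\frac{24n}{u_1\cdots u_{l-1}}\le60n. \tag{11}$$

### Step 4: counting

The spaces $\operatorname{span}(A^iv)$ increase strictly until they reach $V$. So there are $t_1,\dots,t_n\in A^{n-1}$ such that $t_1v,\dots,t_nv$ is a basis of $V$. Put
$$L_{-1}=\mathbf G,\qquad L_j=\bigcap_{i=1}^nt_iH_jt_i^{-1}\quad(j\ge0).$$
These are nested $nD$-closed groups, and $L_j^\circ\subseteq t_iM_jt_i^{-1}$ for $j\ge0$. In particular $L_J^\circ=1$.

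An element $g\in L_j^\circ$ is a linear function of the $n$ vectors $gt_iv\in t_iM_jv$. By (10), its entries are given by fixed polynomials in $nd_j$ parameters, of degree at most one in each. So for every $Q$,
$$h_Q(L_j^\circ)\le(Q+1)^{nd_j}\quad(j\ge0),\qquad h_Q(\mathbf G)\le(Q+1)^N. \tag{12}$$

Let $\iota_j$ be the index of $L_j^\circ$ in $L_j\cap L_{j-1}^\circ$, and put $\omega(Z)=\deg(Z)(nD)^{\dim Z}$. All cosets of a group have the same degree. Thus (4) gives $\iota_j\,\omega(L_j^\circ)\le\omega(L_{j-1}^\circ)$, and also $\omega(\mathbf G)\le(nD)^N$. Multiplying, we get
$$\prod_{j=0}^J\iota_j\le(nD)^N. \tag{13}$$

Each set $At_i$ is covered by $K^{n-1}$ left translates of $A$. By the pigeonhole principle, there are $E_0\subseteq A$ and $z_1,\dots,z_n\in\mathbf G$ such that
$$|E_0|\ge K^{-N}|A|,\qquad z_i^{-1}E_0t_i\subseteq A\quad\text{for all }i.$$
If $X\subseteq E_0$ is $(j+1)$-stable, then Lemma 9(a), applied to each $z_i^{-1}Xt_i$, shows that $X^{-1}X\subseteq L_j$.

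We construct nonempty sets $E_0\supseteq E_1\supseteq\dots\supseteq E_{J+1}$, with $E_j$ contained in a left coset of $L_{j-1}^\circ$. Given $E_j$, let $X$ be a $(j+1)$-core of it. Then $X$ lies in a left coset of $L_j\cap L_{j-1}^\circ$. Let $E_{j+1}$ be a largest intersection of $X$ with a left coset of $L_j^\circ$. With $Q=Q_{J+1}$, (5) gives
$$|E_j|\le\iota_j\,h_Q(L_{j-1}^\circ)^{\theta_{j+1}}\,|E_{j+1}|\qquad(0\le j\le J).$$

We have $|E_{J+1}|=1$, $\theta_1=4$, and $\theta_{j+1}=4\theta_{j-1}$ for $j\ge1$. Multiplying these inequalities and using (11)–(13), we obtain
$$|A|\le(KnD)^N(Q+1)^{4N+4n\sum_{j<J}\theta_jd_j}\le(KnD)^{n^2}(Q+1)^{244n^2}.$$
Finally, $K\le1/\eta$ and $Q+1\le n^{O(\log n)}D/\eta$. So (i) holds, and Theorem 8 is proved. ∎

## 5. The pivot argument

In this section take
$$D=n\cdot n!,\qquad\eta=\frac1{64\,(n!)^2K^9}. \tag{14}$$
Let $A\subseteq\mathbf G$ be a $K$-approximate group satisfying conclusion (ii) of Theorem 8 with these parameters.

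Call a matrix $g$ *regular* if it has $n$ distinct eigenvalues. Its centraliser in $\operatorname{End}V$ is then $k[g]$, and every regular element of $k[g]$ generates that algebra.

**Lemma 11.** *If $g\in A^4$ is regular, then $A^2\cap k[g]$ contains at least $16\,n!\,K^2$ regular elements.*

*Proof.* Work in a basis in which $g$ is diagonal. Put $B=A^2\cap k[g]$. For $i<j$, let $B_{ij}=\{b\in B:b_{ii}=b_{jj}\}$.

Each principal minor of $aga^{-1}$ is a polynomial in $a\in\mathbf G$ of degree at most $n^2\le D$, and it is nonzero at $a=1$. Since $2^n\eta\le1/2$, all these minors are nonzero for at least half of the elements $a\in A$. Let $Y\subseteq A^6$ be the set of conjugates $aga^{-1}$ arising from those $a$. The fibres of $a\mapsto aga^{-1}$ on $A$ have size at most $|B|$, so
$$|Y|\ge\frac{|A|}{2|B|}. \tag{15}$$

Let $\sigma_m$ be the $m$th elementary symmetric function of the eigenvalues of $g$. For $z\in\operatorname{End}V$ and $1\le m\le n$, consider the form
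$$\Phi_m^z(u_0,\dots,u_n)=\sum_{|I|=m}\det(z_{II})\prod_{i\in I}u_i-\sigma_mu_0^m,$$
where $I$ runs over subsets of $\{1,\dots,n\}$. When $u_0=1$, these forms all vanish exactly when $\operatorname{diag}(u_1,\dots,u_n)z$ has the same characteristic polynomial as $g$. So each representation $z=by$ with $b\in B$ and $y\in Y$ gives a common zero with $u_0=1$ and $\operatorname{diag}(u_1,\dots,u_n)=b^{-1}$.

*Each $z\in BY$ has at most $n!$ such representations.* All principal minors of $z$ are nonzero. If $u_0=0$ and $(u_1,\dots,u_n)$ has nonempty support $I$, then
$$\Phi^z_{|I|}(u)=\det(z_{II})\prod_{i\in I}u_i\ne0.$$
Thus the common zero set in $\mathbb P^n$ misses a hyperplane, so it is finite. By Bézout's theorem it has at most $n!$ points.

*Each set $B_{ij}Y$ lies in a hypersurface of degree at most $D$ that does not contain $\mathbf G$.* Substitute $u_j=u_i$ to obtain $n$ forms in $n$ variables, of degrees $1,\dots,n$. Let $\rho(z)$ be their resultant. In any characteristic, the resultant vanishes exactly when the forms have a nontrivial common zero, and it is homogeneous of degree $n!/m$ in the coefficients of the $m$th form [J]. Those coefficients have degree at most $m$ in $z$. Hence $\deg\rho\le n\cdot n!=D$, and $\rho$ vanishes on $B_{ij}Y$.

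We check that $\rho(1)\ne0$. For $z=1$, a common zero with $u_0=0$ makes $\operatorname{diag}(u_1,\dots,u_n)$ nilpotent, so that zero is trivial. A common zero with $u_0=1$ lists the distinct eigenvalues of $g$, which contradicts $u_i=u_j$.

The set $B_{ij}Y\subseteq A^8$ is covered by $K^7$ translates of $A$. Applying (ii) to the corresponding translates of $\rho$ gives
$$|B_{ij}||Y|\le n!\,|B_{ij}Y|\le n!\,K^7\eta|A|.$$
By (14) and (15), it follows that
$$|B_{ij}|\le\frac{|B|}{32\,n!\,K^2}.$$
Since $1\in B_{12}$, we have $|B|\ge32\,n!\,K^2$. Since $\binom n2\le n!$, at least half of the elements of $B$ are regular. ∎

Call an algebra *involved* if it equals $k[g]$ for some regular $g\in A^2$.

**Lemma 12.** *The set of involved algebras is finite, nonempty, and invariant under conjugation by $\langle A\rangle$.*

*Proof.* Finiteness is clear. The discriminant of the characteristic polynomial has degree $n(n-1)\le D$ and is not identically zero on $\mathbf G$. So $A$ contains a regular element.

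If $g\in A^2$ is regular and $a\in A$, apply Lemma 11 to $aga^{-1}\in A^4$. It shows that $a\,k[g]\,a^{-1}$ is involved. ∎

## 6. Proof of Theorem 1

With the parameters (14), conclusion (i) of Theorem 8 gives $|A|\le(n^nK)^{O(n^2)}$.

For regular $g$, the normaliser of $k[g]$ permutes the $n$ eigenlines of $g$. So, in any subgroup of $\mathbf G$, the centraliser of $g$ has index at most $n!$ in the normaliser of $k[g]$.

**The Zariski-dense case.** Theorem 8 applies. If (ii) held, then Lemma 12 would give an abelian subgroup of finite index in $\langle A\rangle$. That subgroup would be dense in the connected nonabelian group $\mathbf G$, which is absurd. So (i) holds.

**The finite case.** Since $|\Gamma|\le q^{n^2}$, we may assume that $q>n^{10n}$. Take $k=\overline{\mathbb F}_q$. Then $\Gamma$ is quasisimple, and it has index at most 2 in $\mathbf G(\mathbb F_q)$ for a suitable, possibly twisted, $\mathbb F_q$-structure on $\mathbf G$. Let $r$ be the rank of $\mathbf G$. We use three known facts.

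**(F1)** Every connected linear algebraic group $\mathbf H$ over $\mathbb F_q$ satisfies
$$(q-1)^{\dim\mathbf H}\le|\mathbf H(\mathbb F_q)|\le(q+1)^{\dim\mathbf H}.$$
This follows from Lang's theorem and the order formula for reductive groups [Ca, §2.9].

**(F2)** For $q>n^{10n}$, the least degree $\kappa$ of a nontrivial complex representation of $\Gamma$ is at least $q^r/4$ [LS].

**(F3)** If $E\subseteq\Gamma$ has density $\alpha>0$, then
$$\frac{|\Gamma|}{|E^2|}\le1+\frac1{\kappa\alpha^2}.$$
If $\kappa\alpha^3>1$, then $E^3=\Gamma$. See [BNP, G, NP].

We first check that $\operatorname{cl}_{nD}(\Gamma)=\mathbf G$. The group $\mathbf G$ has a long root subgroup $\mathbf U=\{1+sX:s\in k\}$, defined over $\mathbb F_q$, with $1+sX\in\Gamma$ for all $s\in\mathbb F_q$. (Take transvections, or Siegel transformations in the orthogonal case.) Since $q>nD$, the group $\operatorname{cl}_{nD}(\Gamma)$ contains $\mathbf U$. It therefore contains the group $\mathbf H$ generated by the $\Gamma$-conjugates of $\mathbf U$.

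The group $\mathbf H$ is closed, connected and defined over $\mathbb F_q$. It contains $\Gamma$, because $\Gamma$ is quasisimple. With $d=\dim\mathbf G$, (F1) gives
$$(q+1)^{\dim\mathbf H}\ge|\Gamma|\ge\tfrac12(q-1)^d>(q+1)^{d-1}.$$
So $\mathbf H=\mathbf G$, as required.

Theorem 8 therefore applies, and we may assume that (ii) holds. Choose a regular $g\in A^2$. Its centraliser in $\mathbf G$ is abelian and contains a maximal torus, so it is a maximal torus. By (F1),
$$|C_\Gamma(g)|\le(q+1)^r\le2q^r.$$
By Lemma 12, there are thus at least $|\Gamma|/(2\,n!\,q^r)$ involved algebras. No two of them share a regular element. Lemma 11 now gives
$$K|A|\ge|A^2|\ge\frac{8K^2|\Gamma|}{q^r}.$$

By (F2), the density $\alpha=|A|/|\Gamma|$ satisfies $\kappa\alpha\ge2K$. Then (F3) gives
$$\frac1{K\alpha}\le1+\frac1{2K\alpha}.$$
Hence $\alpha\ge1/(2K)$. ∎

## 7. Growth, diameter and sharpness

*Proof of Theorem 2.* For $r\le8$ the result follows from the product theorem [PS], if $c$ is small enough. For $r>8$ we have $G=\Gamma/Z(\Gamma)$, where $\Gamma$ is a finite classical group of dimension $n\le2r+1$.

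Let $\tau=|A^3|/|A|$, and let $\tilde A$ be the full preimage of $A$ in $\Gamma$. Then $\tilde A$ generates $\Gamma$, $|\tilde A^3|=\tau|\tilde A|$, and $\tilde A^3\ne\Gamma$. By [Ta, §3], the set $(\tilde A\cup\tilde A^{-1}\cup\{1\})^3$ is a $K$-approximate group of size at most $K|\tilde A|$, for some $K=(2\tau)^{O(1)}$.

By Theorem 1, either $|A|\le(n^nK)^{Cn^2}$ or $|\tilde A|\ge|\Gamma|/(2K^2)$. In the second case, (F2) and (F3) force $q\le\max(n^{10n},32K^6)$, and we use $|A|\le q^{n^2}$. In both cases
$$|A|\le(n^n\tau)^{C'n^2} \tag{16}$$
for an absolute constant $C'$. If $|A|\ge n^{2C'n^3}$, this gives $\tau\ge|A|^{1/(2C'n^2)}$, which proves (a).

For (b) we use a theorem of Freiman (see [To, Chapter 2]). It says that if $|A^2|<\frac32|A|$, then there is a subgroup $H$ of order $|A^2|$ with $A\subseteq aH=Ha$ for all $a\in A$. Such an $H$ would be normal in $G$ with cyclic quotient. Then $H=G$ and $A^2=G$, contrary to hypothesis.

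Hence $\tau\ge3/2$, so $n^n\le\tau^{2n\log n}$. Now (16) gives $|A|\le\tau^{O(n^3\log n)}$, which proves (b). ∎

*Proof of Corollary 4.* Let $S$ be a symmetric generating set containing 1. Then $|S^m|\ge\min(m,|G|)$ for every $m$. Start with $A=S^m$, where $m=\lceil(2r)^{Cr^3}\rceil$. By Theorem 2(a), each cubing either produces $G$ or multiplies $\log|A|$ by at least $1+c/r^2$. So $O(r^2\log\log|G|)$ cubings produce $G$, and the diameter is at most $m(\log|G|)^{O(r^2)}$. The second inequality follows from $2r\le(\log|G|)^{O(1)}$. ∎

*Proof of Proposition 3.* Let $B$ be the upper triangular subgroup of $\Gamma$, and let $s_1,\dots,s_{n-1}$ be the simple reflections. Let
$$A=B\cup Bs_1B\cup\dots\cup Bs_{n-1}B,$$
the union of the parabolic subgroups $B\cup Bs_iB$. This set is symmetric, contains 1 and generates $\Gamma$.

The set $A^m$ lies in the union of the Bruhat cells $BwB$ with $w$ of length at most $m$. There are at most $n^m$ such cells, and each consists of at most $q^m$ left cosets of $B$. Since $B\subseteq A$, it follows that $A$ is a $2n^2q^2$-approximate group, and $2n^2q^2\le q^3$. It also follows that
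$$|A|\le q^2|B|,\qquad|A^3|\le q^5|A|.$$

Both $|B|$ and $|\Gamma:B|$ are at least $q^{\binom n2}$. Hence
$$\min(|A|,|\Gamma|/|A|)\ge q^{\binom n2-2}\ge q^{n^2/4}=K^{n^2/12}.$$

The longest element of the Weyl group has length $\binom n2>3$, so $A^3\ne\Gamma$. The set $A$ is a union of cosets of the centre. Therefore $\bar A^3\ne G$ and $|\bar A^3|\le q^5|\bar A|$. Since $|\bar A|\ge q^{\binom n2}\ge q^{r^2/2}$, we conclude that $|\bar A^3|\le|\bar A|^{1+10/r^2}$. ∎
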